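\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}

\title{Generator extensions and the existence of dynamics for quantum spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\Aloc}{\mathfrak{A}_{\mathrm{loc}}}
\newcommand{\bfe}{\mathbf{e}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\maketitle

\begin{abstract}
Let $\Phi$ be an absolutely summable interaction of a quantum spin system on $\Z^d$ and $\delta_\Phi$ the derivation it defines on the local observables. We construct translation invariant spin-$\frac12$ interactions for which no extension of $\delta_\Phi$ generates a flow on the quasi-local algebra. The same construction gives a negative solution of the generator extension problem for normal $*$-derivations on every infinite dimensional UHF algebra. We also determine how much decay guarantees a dynamics. For a sublinear weight $f$, the condition $\sup_x\sum_{X\ni x}f(|X|)\|\Phi(X)\|<\infty$ does so if and only if $\int_1^\infty f(r)r^{-2}\,dr=\infty$.
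\end{abstract}

\parskip=6pt
\parindent=0pt
\allowdisplaybreaks

\section*{Introduction}

This note is concerned with whether the Heisenberg equation of an infinite quantum spin system has a solution within the algebra of observables. We show that it need not have one, even for a translation invariant interaction with finite energy per site, and we locate the exact rate of decay at which solutions can cease to exist.

We first prove an existence theorem, by following the growth of an observable under a sequence of truncations of the interaction. We then build a chain of anticommuting collective spins along which an observable reaches infinity in finite time. Finally we let other spins decide where the chain is cut off. Any solution of the Heisenberg equation would have to depend continuously on those spins, and we show that it cannot. The precise statements are as follows.

An interaction assigns to each finite set $X\subset\Z^d$ a self-adjoint observable $\Phi(X)$ supported in $X$. For a positive function $f$ put
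\[
\|\Phi\|_f:=\sup_{x\in\Z^d}\sum_{X\ni x}f(|X|)\,\|\Phi(X)\| .
\]
When this is finite for $f=1$, we call $\Phi$ \emph{absolutely summable}. This is a standard hypothesis of equilibrium statistical mechanics \cite{BR2,Israel}, and it ensures that
\[
\delta_\Phi(a):=i\sum_X[\Phi(X),a]
\]
is defined for every local observable $a$. A \emph{dynamics} for $\Phi$ is a flow on the quasi-local algebra whose generator extends $\delta_\Phi$.

Robinson \cite{Robinson} constructed the dynamics for exponential weights $f$; see also \cite[Section 6.2.1]{BR2}. Propagation estimates \cite{LR,NOS} allow slower decay, and what their proof uses is the finiteness of $\|\Phi\|_f$ for $f(r)=r$. Criteria of a different kind, suited to dimensions one and two, are phrased in terms of surface energies \cite{Kishimoto,BK}. These results leave open whether absolute summability is enough.

The derivation $\delta_\Phi$ is \emph{normal}: its domain is the union of an increasing sequence of full matrix algebras, dense in a UHF algebra. The generator extension problem, which belongs to the programme of Powers and Sakai \cite{PS}, \cite[Chapter 4]{Sakai}, asks whether every normal $*$-derivation extends to the generator of a flow. Quasi-free derivations associated with symmetric operators show that the \emph{closure} need not be a generator, and their extensions were studied by Price \cite{Price}. The difficulty is to exclude all extensions, including those that have none of the symmetries of the original derivation. We know of no published example in which this is done.

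In Theorem \ref{invariant} and Corollary \ref{UHF} we answer both questions in the negative. For every $d\geq1$ and every $\gamma<1$ there is a translation invariant spin-$\frac12$ interaction on $\Z^d$ with
\[
\sum_{X\ni0}|X|^\gamma\,\|\Phi(X)\|<\infty
\]
that has no dynamics. In the other direction, Theorem \ref{existence} produces the dynamics under a condition weaker than finiteness of the first moment. Together these give Theorem \ref{dichotomy}: if $f(r)$ is nondecreasing and $f(r)/r$ is nonincreasing, then all interactions with $\|\Phi\|_f<\infty$ have a dynamics exactly when
\[
\int_1^\infty\frac{f(r)}{r^2}\,dr=\infty .
\]
Thus the weight $r/\log r$ suffices and $r/(\log r)^{1+\varepsilon}$ does not. Within the class of translation invariant interactions we obtain the exact power, but the threshold only up to a logarithm (Remark \ref{gap}).

{\bf Notation.} Each site $x\in\Z^d$ carries a matrix algebra $M_{q_x}(\C)$ with $q_x\geq2$. We write $\A$ for their $C^*$-tensor product, $\A_X$ for the subalgebra belonging to $X\subset\Z^d$, and $\Aloc$ for the union of the $\A_X$ with $X$ finite. A \emph{flow} is a point-norm continuous one-parameter group of $*$-automorphisms. Whenever we speak of translation invariance, $q_x=q$ is constant. Cubes such as $[0,L)^d$ are understood as subsets of $\Z^d$, and $\bfe:=(1,0,\dots,0)$.

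\section{Interactions with a dynamics}

Throughout this section $\Phi$ is a nonzero absolutely summable interaction, and $\delta=\delta_\Phi$ has domain $\Aloc$. We call $\delta$ a \emph{pregenerator} if it is closable and its closure generates a flow. In that case $\Phi$ has exactly one dynamics.

The derivation $\delta$ is a pointwise limit of inner $*$-derivations, so $\|a+\lambda\delta(a)\|\geq\|a\|$ for all real $\lambda$. The generation theorem for derivations therefore takes the following form.

\begin{prop}[{\cite[Theorem 3.2.50]{BR1}}]
\label{range}
The derivation $\delta$ is a pregenerator if and only if $(1+\delta)\Aloc$ and $(1-\delta)\Aloc$ are both dense in $\A$.
\end{prop}

\begin{defn}
The \emph{truncated first moment} of $\Phi$ is the nondecreasing function
\[
m(r):=\sup_{x}\sum_{X\ni x}\min\{|X|,r\}\,\|\Phi(X)\|,\qquad r\geq1 .
\]
The \emph{influence} of the site $x$ on $a\in\Aloc$, and the \emph{size} of $a$, are
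\[
c_x(a):=\sup\big\{\|[u,a]\|:u\in\A_{\{x\}}\text{ unitary}\big\},\qquad s(a):=\sum_xc_x(a).
\]
\end{defn}

The size is a version of Liggett's seminorm for interacting particle systems \cite[Chapter I]{Liggett}, which was carried over to UHF algebras by Matsui \cite{Matsui}. The next two estimates are of the Lieb--Robinson type \cite{LR}, and we give the proofs in order to have the constants.

\begin{lemma}
\label{commutator}
For $a\in\Aloc$, $X$ finite and $b\in\A_X$ we have $\|[b,a]\|\leq2\|b\|\sum_{x\in X}c_x(a)$.
\end{lemma}
\begin{proof}
Let $T_x(a)$ be the Haar average of $uau^*$ over the unitary group of $\A_{\{x\}}$. The maps $T_x$ are commuting contractions and $\|a-T_x(a)\|\leq c_x(a)$. Their product over $x\in X$ therefore sends $a$ to an element that commutes with $\A_X$ and lies within $\sum_{x\in X}c_x(a)$ of $a$.
\end{proof}

For $k\geq1$ and a finite set $\Lambda$ we write
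\[
H_{k,\Lambda}:=\sum_{X\subset\Lambda,\ |X|\leq k}\Phi(X),\qquad
K_{xy}:=\sum_{X\ni x,y,\ |X|\leq k}\|\Phi(X)\| .
\]
The column sums of the nonnegative matrix $K$ are at most $m(k)$, so $K$ acts on $\ell^1(\Z^d)$ with norm at most $m(k)$.

\begin{lemma}
\label{growth}
Let $a\in\Aloc$ and $a(t):=e^{itH_{k,\Lambda}}ae^{-itH_{k,\Lambda}}$. Then for $t\geq0$ there is a coordinatewise inequality $c(a(t))\leq e^{4tK}c(a)$. In particular $s(a(t))\leq e^{4m(k)t}s(a)$.
\end{lemma}
\begin{proof}
Write $H=H_{k,\Lambda}$, let $u\in\A_{\{x\}}$ be unitary and put $g(t):=[u,a(t)]$. By the Jacobi identity,
\[
g'(t)=i[H,g(t)]+i[[u,H],a(t)].
\]
The first term generates isometries. In the second, $[u,H]$ is a sum over sets $X\ni x$ with $|X|\leq k$ of elements of $\A_X$ of norm at most $2\|\Phi(X)\|$. Duhamel's formula and Lemma \ref{commutator} give
\[
c_x(a(t))\leq c_x(a)+4\int_0^t\sum_yK_{xy}\,c_y(a(t'))\,dt'.
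\]
The elements $a(t)$ are supported in a fixed finite set, so the vectors $c(a(t))$ are bounded in $\ell^1$. Iterating the inequality proves the lemma.
\end{proof}

When $m$ is unbounded, Lemma \ref{growth} says nothing in the limit $k\to\infty$. However, an observable of size $s$ is hardly affected by terms involving many more than $s$ sites. We therefore raise the cutoff $k$ each time the bound on the size doubles.

\begin{thm}
\label{existence}
Suppose that
\begin{equation}
\label{osgood}
\int_1^\infty\frac{dr}{r\,m(r)}=\infty .
\end{equation}
Then $\delta_\Phi$ is a pregenerator.
\end{thm}
\begin{proof}
The hypothesis is unchanged when $\Phi$ is replaced by $-\Phi$. By Proposition \ref{range} and the Hahn--Banach theorem, it is enough to show that a functional $\omega\in\A^*$ with $\|\omega\|\leq1$ and $\omega\circ\delta=\omega$ on $\Aloc$ is zero. For $n\geq0$ put
\[
M_n:=\sup\big\{|\omega(a)|:a\in\Aloc,\ \|a\|\leq1,\ s(a)\leq2^n\big\},\qquad
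\tau_n:=\frac{\log2}{4m(4^n)} .
\]
We claim that
\begin{equation}
\label{step}
M_n\leq e^{-\tau_n}M_{n+1}+2^{-n}.
\end{equation}
Take $a$ as in the definition of $M_n$, set $k=4^n$, and let $a(t)$ be as in Lemma \ref{growth}. Since $a(t)$ is local,
\[
\frac{d}{dt}\,e^{-t}\omega(a(t))=e^{-t}\omega\big(i[H_{k,\Lambda},a(t)]-\delta(a(t))\big).
\]
Moreover $s(a(\tau_n))\leq2^{n+1}$, and so
\begin{equation}
\label{duhamel}
|\omega(a)|\leq e^{-\tau_n}M_{n+1}+\int_0^{\tau_n}\big\|\delta(a(t))-i[H_{k,\Lambda},a(t)]\big\|\,dt .
\end{equation}
The sets omitted from $H_{k,\Lambda}$ satisfy $|X|>k$ or $X\not\subset\Lambda$. For each site $y$ we have
\[
\sum_{X\ni y,\ |X|>k}\|\Phi(X)\|\leq\frac{m(k)}{k},\qquad
\varepsilon_\Lambda(y):=\sum_{X\ni y,\ X\not\subset\Lambda}\|\Phi(X)\|\leq m(1).
\]
By Lemmas \ref{commutator} and \ref{growth}, the integrand in \eqref{duhamel} is at most
\[
\frac{2m(k)}{k}\,2^ne^{4m(k)t}+2\sum_y\varepsilon_\Lambda(y)\,\big(e^{4\tau_nK}c(a)\big)_y .
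\]
The integral of the first term over $[0,\tau_n]$ equals $2^n/(2k)\leq2^{-n}$. The second term tends to zero as $\Lambda$ increases to $\Z^d$, by dominated convergence. This proves \eqref{step}.

As $m$ is monotone, \eqref{osgood} means that $\sum_n\tau_n=\infty$. Iterating \eqref{step} and using $M_j\leq1$, we find $M_n\leq2^{1-n}$. The sequence $M_n$ is nondecreasing, so it vanishes identically. Hence $\omega=0$.
\end{proof}

\begin{rmk}
Condition \eqref{osgood} has the form of the classical non-explosion criterion for Markov branching processes \cite[Chapter V]{Harris}, with $|X|$ in the r\^ole of the number of offspring. The proof uses neither the geometry of $\Z^d$ nor any bound on the dimensions $q_x$.
\end{rmk}

\section{A chain of anticommuting strings}

We will need two families of products of Pauli matrices such that every member of the first anticommutes with every member of the second. Many weak terms can then act as a single strong one. The rows and columns of the Bacon--Shor code \cite{Bacon} have this property, and collective enhancement of weak couplings is also the principle behind fast state transfer protocols \cite{Eldredge}. For translation invariance we need each family to consist of \emph{all} translates of one string within a large window. We achieve this with cubes and grids.

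For $n\geq0$ let $W_n:=[0,4^n)^d$. For even $k\geq0$ define
\begin{align*}
C_k&:=3\cdot4^{k+1}\bfe+[0,2^k)^d,\\
G_k&:=3\cdot4^{k+1}\bfe+\big((2^k\Z)^d\cap[-4^{k+1},4^{k+1}]^d\big),
\end{align*}
and set
\[
S_n:=\begin{cases}C_n& n\text{ even},\\ G_{n-1}\cup G_{n+1}& n\text{ odd}.\end{cases}
\]

\begin{lemma}
\label{crossing}
Let $k$ be even, $n$ odd, $v\in W_k$ and $v'\in W_n$. Then $(S_k+v)\cap(S_n+v')$ consists of one point if $|n-k|=1$, and is empty otherwise. Each point of $\Z^d$ belongs to $S_j+W_j$ for at most three values of $j$.
\end{lemma}
\begin{proof}
For even $k$, all points of $(C_k\cup G_k)+W_{k+1}$ have first coordinate in $[2\cdot4^{k+1},5\cdot4^{k+1}]$. These intervals are pairwise disjoint. This proves the last assertion and settles the case $|n-k|\neq1$.

If $|n-k|=1$, it shows that we need only count the points of $(C_k+v)\cap(G_k+v')$. The cube $[0,2^k)^d+v-v'$ is contained in $[-4^{k+1},4^{k+1}]^d$, and it contains exactly one point of $(2^k\Z)^d$.
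\end{proof}

We call $y\in\Z^d$ a \emph{data site} if $y_1\equiv0\pmod5$, a \emph{control site} if $y_1\equiv\pm1$, and a \emph{blank site} if $y_1\equiv\pm2$. Only the set $D$ of data sites is used in this section.

At every site choose orthonormal vectors $|0\rangle$ and $|1\rangle$, and put
\[
\sigma^1:=|0\rangle\langle1|+|1\rangle\langle0|,\qquad
\sigma^3:=|0\rangle\langle0|-|1\rangle\langle1|,\qquad
E:=|1\rangle\langle1| .
\]
A subscript indicates the site at which an operator acts. For $n\geq0$ and $x\in\Z^d$ define
\[
P_n(x):=\begin{cases}\prod_{y\in5S_n+x}\sigma^3_y& n\text{ even},\\[3pt] \prod_{y\in5S_n+x}\sigma^1_y& n\text{ odd},\end{cases}
\qquad\qquad
h_n:=\frac1{4^{dn}}\sum_{v\in W_n}P_n(5v).
\]
Each $h_n$ is a local self-adjoint contraction in $\A_D$, and $h_0$ is $\sigma^3$ at a single site. Since $\sigma^1\sigma^3=-\sigma^3\sigma^1$, Lemma \ref{crossing} shows that for $v\in W_k$ and $v'\in W_n$ the strings $P_k(5v)$ and $P_n(5v')$ anticommute if $|n-k|=1$ and commute otherwise. Consequently
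\begin{equation}
\label{relations}
h_nh_{n+1}=-h_{n+1}h_n,\qquad h_nh_k=h_kh_n\quad\text{if }|n-k|\neq1 .
\end{equation}
These are the exchange relations of the terms of an Ising chain. We use the standard fact that the ordered products
\[
\gamma_n:=h_0h_1\cdots h_n,\qquad n\geq0,
\]
behave like Jordan--Wigner fermions.

\begin{lemma}
\label{state}
There is a state $\omega$ of $\A_D$ such that $\omega(h_0)=1$, and such that $\omega(h_n^2)=1$ and $\omega(\gamma_n)=0$ for all $n\geq1$.
\end{lemma}
\begin{proof}
Fix $L$ and a finite set of data sites supporting the strings $P_n(5v)$ with $n\leq L$ and $v\in W_n$. On the tensor product of the spaces $\C|0\rangle+\C|1\rangle$ over this set, these strings are self-adjoint unitaries. Let $\Gamma$ be the finite group generated by the products $P_n(5v)P_n(5v')$ with $n\leq L$ odd and $v,v'\in W_n$. It permutes the standard basis, so
\[
\xi:=\sum_{g\in\Gamma}g\,|0\cdots0\rangle
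\]
is a nonzero $\Gamma$-invariant vector.

For even $n\leq L$ the strings $P_n(5v)$ commute with $\Gamma$ and fix $|0\cdots0\rangle$, so they fix $\xi$. Thus $h_0\xi=\xi$, and $h_n^2\xi=\xi$ for all $n\leq L$. Extend the vector state of $\xi$ to $\A_D$, and let $\omega$ be a weak$^*$ cluster point of these states as $L\to\infty$. Then $\omega(h_0)=\omega(h_n^2)=1$.

It follows that $\omega(h_0a)=\omega(a)=\omega(ah_0)$ for all $a\in\A_D$. For $n\geq1$ the element $\gamma_n$ anticommutes with $h_0$, whence $\omega(\gamma_n)=0$.
\end{proof}

From now on $(\beta_n)_{n\geq0}$ denotes a sequence of positive numbers with
\begin{equation}
\label{beta}
\beta_0=1,\qquad\sum_{n\geq1}\beta_n\leq\frac14,
\end{equation}
and we put
\[
r_n:=(\beta_{n-1}\beta_n)^{-1/2},\qquad H_N:=\frac12\sum_{n=1}^Nr_nh_n,\qquad n,N\geq1 .
\]
The next result says that the first spin of the chain detects the parity of its length $N$, however large $N$ is. The computation is a quantitative form of the Stern--Stolz divergence theorem for continued fractions; see \cite{Wall}.

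\begin{prop}
\label{parity}
Let $N\geq1$ and let $(\rho_t)_{t\geq0}$ be a weak$^*$ continuous family of states of $\A_D$ with $\rho_0=\omega$. Suppose that
\[
\frac{d}{dt}\rho_t(a)=\rho_t(i[H_N,a]),\qquad a\in\A_D\cap\Aloc .
\]
Then $\int_0^\infty e^{-t}\rho_t(h_0)\,dt$ is at least $\frac34$ if $N$ is even, and at most $\frac14$ if $N$ is odd.
\end{prop}
\begin{proof}
By \eqref{relations}, $h_n^2$ commutes with $H_N$, so $\rho_t(h_n^2)=1$. As $0\leq h_n^2\leq1$, the Cauchy--Schwarz inequality gives $\rho_t(ah_n^2)=\rho_t(a)$ for all $a\in\A_D$.

For $j\geq1$, the element $h_j$ anticommutes with $\gamma_n$ if $j\in\{n,n+1\}$ and commutes with it otherwise. Hence
\[
i[H_N,\gamma_n]=-i\big(r_n\gamma_{n-1}h_n^2+r_{n+1}\gamma_{n+1}\big),\qquad0\leq n\leq N,
\]
where the first term is absent for $n=0$ and the second for $n=N$. With the same convention, the bounded functions $y_n(t):=i^n\rho_t(\gamma_n)$ satisfy
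\[
y_n'=r_ny_{n-1}-r_{n+1}y_{n+1},\qquad y_0(0)=1,\qquad y_n(0)=0\quad(n\geq1).
\]
Put $u_n:=\beta_n^{-1/2}\int_0^\infty e^{-t}y_n(t)\,dt$ for $0\leq n\leq N$, and $u_{N+1}:=0$. The number to be estimated is $u_0$. Integration by parts gives
\begin{equation}
\label{recurrence}
u_0+u_1=1,\qquad u_{n-1}=u_{n+1}+\beta_nu_n\quad(1\leq n\leq N).
\end{equation}
If $u_N$ were zero, then every $u_n$ would be zero, contrary to the first equation. So we may set $v_n:=u_n/u_N$. Solving \eqref{recurrence} downwards from $n=N$ shows that $v_n\geq0$ and that
\[
v_n=\chi_n+\sum_{\substack{n<j\leq N\\ j-n\text{ odd}}}\beta_jv_j,
\]
where $\chi_n=1$ if $N-n$ is even and $\chi_n=0$ otherwise.

By \eqref{beta}, the number $V:=\max_nv_n$ satisfies $V\leq1+V/4$. Thus $V\leq\frac43$ and $\chi_n\leq v_n\leq\chi_n+\frac13$. Since $u_0=v_0/(v_0+v_1)$, the result follows.
\end{proof}

\section{Interactions without a dynamics}

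We now construct a single interaction that reduces to each of the Hamiltonians $H_N$ in a suitable state of the remaining spins. We then choose $(\beta_n)$ to obtain the decay announced in the introduction.

\subsection{The obstruction to generator extensions}

For $n\geq1$ and $x\in\Z^d$ put
\[
p_n:=(15\cdot4^n+1)\bfe,\qquad X_n:=5S_n\cup\{p_n,-p_n\},\qquad J_n:=\frac{r_n}{2\cdot4^{dn}},
\]
and
\[
\varphi_{n,x}:=J_n\,E_{x+p_n}E_{x-p_n}P_n(x)\in\A_{X_n+x}.
\]
The three operators in this product act on disjoint sets of sites, so $\varphi_{n,x}$ is self-adjoint and has norm $J_n$.

\begin{defn}
Let $I_0:=\{(n,5v):n\geq1,\ v\in W_n\}$. A set $I$ of pairs $(n,x)$ is \emph{admissible} if it contains $I_0$ and
\[
\kappa(I):=\sup_y\sum_{(n,x)\in I,\ y\in X_n+x}J_n<\infty .
\]
For such $I$, we let $\Phi_I(X)$ be the sum of the $\varphi_{n,x}$ over the finitely many $(n,x)\in I$ with $X_n+x=X$.
\end{defn}

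The interaction $\Phi_I$ is absolutely summable. For $N\geq1$ consider the set of control sites
\[
O_N:=\{5v\pm p_n:1\leq n\leq N,\ v\in W_n\}.
\]
Let $\omega_N$ be the product of the state $\omega$ of Lemma \ref{state} on the data sites, the vector state $|1\rangle$ at each site of $O_N$, and the vector state $|0\rangle$ at every other site. The sets $O_N$ increase, so the states $\omega_N$ converge in the weak$^*$ topology of $\A^*$.

\begin{lemma}
\label{controls}
Let $n\geq1$ and $x\in\Z^d$.
\begin{enumerate}
\item If $x\notin D$, then at least one of $x+p_n$ and $x-p_n$ is blank.
\item If $x\in D$, then $x+p_n$ and $x-p_n$ both belong to $O_N$ if and only if $n\leq N$ and $x\in5W_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $x_1\equiv1$ or $2\pmod5$ then $x+p_n$ is blank, and if $x_1\equiv3$ or $4$ then $x-p_n$ is blank. This proves the first statement.

In the second statement the condition is clearly sufficient. Conversely, suppose that both sites belong to $O_N$. Their residues modulo $5$ force
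\[
x+p_n=5v+p_j,\qquad x-p_n=5v'-p_k
\]
for some $j,k\leq N$, $v\in W_j$ and $v'\in W_k$. Put $l:=\max\{j,k\}$. Subtracting the two equations gives
\[
6\cdot4^n=3\cdot4^j+3\cdot4^k+v_1-v_1',\qquad|v_1-v_1'|<4^l .
\]
If $l>n$, the right side exceeds $2\cdot4^l\geq8\cdot4^n$. If $l\leq n$ and $\min\{j,k\}<n$, it is less than $5\cdot4^n$. Therefore $j=k=n$ and $x=5v$.
\end{proof}

The translates $\varphi_{n,x}$ with $x\notin D$ can flip control spins, so these spins are not conserved in general. We show that in the states $\omega_N$ they stay fixed nevertheless, under any flow that solves the Heisenberg equation for local observables.

\begin{lemma}
\label{frozen}
Let $I$ be admissible and suppose that $\alpha$ is a dynamics for $\Phi_I$. Then the states $\rho_t:=\omega_N\circ\alpha_t$, $t\geq0$, satisfy
\[
\frac{d}{dt}\rho_t(a)=\rho_t(i[H_N,a]),\qquad a\in\A_D\cap\Aloc .
\]
\end{lemma}
\begin{proof}
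Because the generator of $\alpha$ extends $\delta_{\Phi_I}$, we have
\begin{equation}
\label{heisenberg}
\frac{d}{dt}\rho_t(a)=i\sum_{(n,x)\in I}\rho_t([\varphi_{n,x},a]),\qquad a\in\Aloc,
\end{equation}
and the series converges absolutely. For $y\notin D$ define a projection $F_y$ by $F_y:=1-E_y$ if $y\in O_N$, and $F_y:=E_y$ otherwise. Put
\[
\eta(t):=\sup_{y\notin D}\rho_t(F_y).
\]
Then $\eta(0)=0$, and $\eta$ is Lipschitz by \eqref{heisenberg}.

Suppose that $[\varphi_{n,x},F_y]\neq0$. Since $F_y$ commutes with every $E_z$, we have $y\in5S_n+x$, and hence $x\notin D$. By Lemma \ref{controls}, one of the sites $z=x\pm p_n$ is blank. The projection $F_z=E_z$ is then a factor of $\varphi_{n,x}$, and it commutes with both $\varphi_{n,x}$ and $F_y$. So $[\varphi_{n,x},F_y]=F_z[\varphi_{n,x},F_y]F_z$, and
\[
|\rho_t([\varphi_{n,x},F_y])|\leq2J_n\,\rho_t(F_z)\leq2J_n\,\eta(t).
\]
Inserting this in \eqref{heisenberg} gives $\eta(t)\leq2\kappa(I)\int_0^t\eta(t')\,dt'$. By Gronwall's inequality $\eta=0$. Consequently $\rho_t(F_yb)=0$ for all $y\notin D$ and $b\in\A$.

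Now let $a\in\A_D\cap\Aloc$. If $x\notin D$, then $[\varphi_{n,x},a]=F_z[\varphi_{n,x},a]$ for a blank site $z$, and this term contributes nothing to \eqref{heisenberg}. If $x\in D$, then
\[
[\varphi_{n,x},a]=J_n\,E_{x+p_n}E_{x-p_n}[P_n(x),a].
\]
Its expectation is $J_n\rho_t([P_n(x),a])$ when both sites $x\pm p_n$ lie in $O_N$, and zero otherwise. By Lemma \ref{controls} and the inclusion $I_0\subset I$, the right side of \eqref{heisenberg} equals
\[
i\sum_{n=1}^NJ_n\sum_{v\in W_n}\rho_t([P_n(5v),a])=\rho_t(i[H_N,a]).\qedhere
\]
\end{proof}

We can now prove the central result.

\begin{thm}
\label{noextension}
Let $(\beta_n)$ satisfy \eqref{beta} and let $I$ be admissible. Then no extension of $\delta_{\Phi_I}$ generates a flow on $\A$.
\end{thm}
\begin{proof}
Suppose that $\alpha$ is a dynamics for $\Phi_I$. Then
\[
b:=\int_0^\infty e^{-t}\alpha_t(h_0)\,dt
\]
is an element of $\A$, so the sequence $\omega_N(b)$ converges. By Lemma \ref{frozen} and Proposition \ref{parity}, however, $\omega_N(b)\geq\frac34$ for even $N$ and $\omega_N(b)\leq\frac14$ for odd $N$.
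\end{proof}

In particular, the thermodynamic limit of the time evolution cannot be rescued by a choice of volumes or of boundary conditions.

\begin{corl}
\label{nolimit}
Let $I$ be admissible, and let $L_j\in\A$ be any sequence of self-adjoint elements such that $i[L_j,a]\to\delta_{\Phi_I}(a)$ for all $a\in\Aloc$. Then there are $a\in\Aloc$ and $t\in\R$ for which $e^{itL_j}ae^{-itL_j}$ does not converge in norm.
\end{corl}
\begin{proof}
Otherwise the limits define a one-parameter group $\alpha$ of $*$-automorphisms of $\A$. By dominated convergence, $\alpha_t(a)-a=\int_0^t\alpha_{t'}(\delta_{\Phi_I}(a))\,dt'$ for local $a$. So $\alpha$ is a dynamics for $\Phi_I$, contrary to Theorem \ref{noextension}.
\end{proof}

\subsection{The decay threshold}

A \emph{weight} is a function $f:[1,\infty)\to(0,\infty)$ such that $f(r)$ is nondecreasing and $f(r)/r$ is nonincreasing. Examples are $r^\gamma$ for $0\leq\gamma\leq1$, and
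\[
f_\nu(r):=\frac{r}{(\nu+\log r)^\nu},\qquad\nu>0 .
\]
Given a weight $f$, we write $w_n:=f(2^{dn})/2^{dn}$. This sequence is nonincreasing.

We have $|C_k|=2^{dk}$ and $|G_k|=(2^{k+3}+1)^d$. So there is a constant $B\geq1$, depending only on $d$, with
\begin{equation}
\label{sizes}
2^{dn}\leq|X_n|\leq B\,2^{dn},\qquad\diam X_n\leq B\,4^n .
\end{equation}
Since $f(Br)\leq Bf(r)$, it follows that
\begin{equation}
\label{cost}
|X_n|\,f(|X_n|)\,J_n\leq B^2r_nw_n .
\end{equation}

\begin{thm}
\label{dichotomy}
Let $d\geq1$ and the dimensions $q_x\geq2$ be arbitrary. For a weight $f$ the following are equivalent:
\begin{enumerate}
\item $\int_1^\infty f(r)r^{-2}\,dr=\infty$;
\item $\delta_\Phi$ is a pregenerator for every interaction with $\|\Phi\|_f<\infty$;
\item every interaction with $\|\Phi\|_f<\infty$ has a dynamics.
\end{enumerate}
\end{thm}
\begin{proof}
$1.\Rightarrow2.$ The two monotonicity properties of $f$ give $\min\{|X|,r\}\leq f(|X|)\,r/f(r)$. Hence $m(r)\leq\|\Phi\|_f\,r/f(r)$, and Theorem \ref{existence} applies.

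$2.\Rightarrow3.$ The closure of $\delta_\Phi$ generates a dynamics.

$3.\Rightarrow1.$ Suppose that the integral is finite, which is to say that $\sum_nw_n<\infty$. Put $\beta_0:=1$ and $\beta_n:=\varepsilon w_n$ for $n\geq1$, with $\varepsilon>0$ so small that \eqref{beta} holds. Then $r_nw_n\leq1/\varepsilon$ for $n\geq2$.

A site belongs to $X_n+5W_n$ for at most three values of $n$. For data sites this is Lemma \ref{crossing}, and for control sites it holds because the sets $5W_n\pm p_n$ are pairwise disjoint. For a given $n$, the site belongs to at most $|X_n|$ translates of $X_n$. By \eqref{cost},
\[
\sup_y\sum_{(n,x)\in I_0,\ y\in X_n+x}f(|X_n|)J_n\leq3B^2\sup_nr_nw_n<\infty .
\]
Since $f\geq f(1)>0$, the set $I_0$ is admissible, and $\|\Phi_{I_0}\|_f<\infty$. By Theorem \ref{noextension}, $\Phi_{I_0}$ has no dynamics.
\end{proof}

\begin{corl}
\label{UHF}
Every infinite dimensional UHF algebra has a normal $*$-derivation that does not extend to the generator of a flow.
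\end{corl}
\begin{proof}
Such an algebra can be written as $\bigotimes_{x\in\Z}M_{q_x}(\C)$ with all $q_x\geq2$. Apply Theorem \ref{dichotomy} with $f=1$.
\end{proof}

For a translation invariant interaction every scale contributes at every site, and the supremum over $n$ in the last proof becomes a sum.

\begin{thm}
\label{invariant}
Let $d\geq1$, $q\geq2$, and let $f$ be a weight with
\begin{equation}
\label{root}
\int_1^\infty\sqrt{\frac{f(r)}{r}}\ \frac{dr}{r}<\infty .
\end{equation}
Then there is a translation invariant interaction $\Phi$ with $\|\Phi\|_f<\infty$ that has no dynamics. This applies to $f(r)=r^\gamma$ for every $0\leq\gamma<1$, and to $f_\nu$ for every $\nu>2$.
\end{thm}
\begin{proof}
Condition \eqref{root} says that $\sum_n\sqrt{w_n}<\infty$. Put $\beta_0:=1$ and $\beta_n:=\varepsilon\sqrt{w_n}$ for $n\geq1$, with $\varepsilon>0$ so small that \eqref{beta} holds. Then $r_nw_n\leq\sqrt{w_n}/\varepsilon$ for $n\geq2$.

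Let $I$ be the set of all pairs $(n,x)$, so that $\Phi_I$ is translation invariant. For every site $y$, \eqref{cost} gives
\[
\sum_{(n,x):\ y\in X_n+x}f(|X_n|)J_n=\sum_{n\geq1}|X_n|\,f(|X_n|)\,J_n\leq B^2\sum_{n\geq1}r_nw_n<\infty .
\]
Thus $I$ is admissible and $\|\Phi_I\|_f<\infty$, and Theorem \ref{noextension} applies.
\end{proof}

\begin{corl}
For every $d\geq1$ there is a translation invariant spin-$\frac12$ interaction $\Phi$ on $\Z^d$ without a dynamics such that
\[
\sum_{X\ni0}\big(|X|^\gamma+(\diam X)^{\gamma d/2}\big)\|\Phi(X)\|<\infty\qquad\text{for all }0\leq\gamma<1 .
\]
\end{corl}
\begin{proof}
Take the interaction of Theorem \ref{invariant} for $q=2$ and $f=f_3$. By \eqref{sizes}, we have $(\diam X_n)^{d/2}\leq B^{d/2}|X_n|$.
\end{proof}

\begin{rmk}
\label{gap}
By Theorem \ref{dichotomy}, the weight $f_\nu$ guarantees a dynamics for all interactions precisely when $\nu\leq1$. For translation invariant interactions we have shown that it does so for $\nu\leq1$ and fails to do so for $\nu>2$. The range $1<\nu\leq2$ is not decided here. We also make no claim that $d/2$ is the best exponent for decay in the diameter.
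\end{rmk}

\end{document}
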